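\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tC}{\widetilde C}
\newcommand{\tc}{\widetilde c}
\newcommand{\rB}{\mathrm B}
\newcommand{\red}{\mathrm{red}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\sst}{\mathrm{ss}}
\newcommand{\Hig}{\mathrm{Higgs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\LS}{\mathrm{LS}}
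\newcommand{\Loc}{\mathrm{Loc}}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \textit{#2}\par}

\title[Dolbeault Langlands for reduced cameral curves]{The Dolbeault geometric Langlands correspondence for reductive groups with reduced cameral curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Dolbeault geometric Langlands conjecture of P\u{a}durariu and Toda, for every connected reductive group and every curve of genus at least two, over the open subset of the Hitchin base where the cameral curve is reduced. There is no condition on its singularities or on the number of its components. This extends a theorem of Toda, which treats $\mathrm{GL}_r$, $\mathrm{SL}_r$ and $\mathrm{PGL}_r$ for spectral curves that are integral or have type $A$ singularities.

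The main step is to show that the Poincar\'e line bundle of two dual Hitchin systems has a Cohen--Macaulay extension which is flat over both factors. We obtain this by reducing the kernel of the de Rham geometric Langlands equivalence modulo a large prime. The weight estimates required by the limit category follow from the Cohen--Macaulay property.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
Fix a smooth projective curve $C$ of genus $g\ge2$ over an algebraically closed field $k$ of characteristic zero, a connected reductive group $G$, and its Langlands dual $\check G$. The derived stack of $G$-Higgs bundles carries the Hitchin map $h\colon\Hig_G\to\rB_G$, and each point of $\rB_G$ determines a cameral cover of $C$. Let $\rB_G^{\red}\subset\rB_G$ be the open subset where this cover is reduced, that is, where the Higgs field is generically regular semisimple.

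\begin{mainthm}
For every connected reductive group $G$, the Dolbeault geometric Langlands conjecture of \cite{PT} holds over $\rB_G^{\red}$.
\end{mainthm}

We make three remarks on this statement.
\begin{itemize}
\item For $\mathrm{GL}_r$, $\mathrm{SL}_r$ and $\mathrm{PGL}_r$, the set $\rB_G^{\red}$ parametrizes all reduced spectral curves. It contains the open set of the main theorem of \cite{T2}, and is strictly larger for $r\ge3$.
\item The group may be of any Lie type and any isogeny type, and all degrees and central weights are allowed.
\item We do not prove the conjecture over non-reduced cameral curves. Our argument uses that regular Higgs bundles are dense in each Hitchin fiber and that automorphism groups are diagonalizable. These properties fail over the nilpotent cone.
\end{itemize}

\subsection{The Dolbeault geometric Langlands conjecture}
Let $\chi\in\pi_1(G)$, and let $w\in\pi_1(\check G)$, which we also regard as a character of the center $Z_G$. The component $\Hig_G(\chi)$ is not quasi-compact unless $G$ is a torus. P\u{a}durariu and Toda attach to it a \emph{limit category}, cut out by bounds on $\mathbb G_m$-weights; see Subsection~\ref{ss:limit}. Refining the proposal of Donagi--Pantev \cite{DP}, they make the following conjecture, in which $\mathcal N$ denotes nilpotent singular support \cite{AG}.

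\begin{conj}[{\cite[Conjecture 1.1]{PT}}]\label{conj}
There is a $\rB_G$-linear equivalence
\[
\IndCoh_{\mathcal N}(\Hig_{\check G}(w)^{\sst})_{-\chi}\simeq\IndL_{\mathcal N}(\Hig_G(\chi))_w .
\]
\end{conj}

The conjecture is said to hold over an open subset of $\rB_G$ if there is such an equivalence after both stacks are restricted to it. Let $B$ be the classical Hitchin base. Write $\X$ and $\Y$ for the classical Higgs stacks of $\check G$ and $G$ over the reduced locus $B^{\red}$. The Main Theorem follows from the next result by restoring a trivial derived factor.

\begin{thm}[Theorems \ref{thm:CM} and \ref{thm:main}]\label{thm:intro}
The Poincar\'e line bundle extends to a sheaf $\cP$ on $\X\times_B\Y$ with the following properties.
\begin{enumerate}
\item It is flat over $\X$ and over $\Y$, with maximal Cohen--Macaulay fibers.
\item Over any open subset of $B^{\red}$, it is the kernel of an equivalence
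\[
\Phi\colon\IndCoh_{\mathcal N}(\X(w)^{\sst})_{-\chi}\xrightarrow{\ \sim\ }\IndL_{\mathcal N}(\Y(\chi))_w .
\]
\end{enumerate}
\end{thm}

The Whittaker normalization, conjectured for $\mathrm{GL}_r$ in \cite[Conjecture 4.4]{T1} and proved over the type $A$ locus in \cite{T2}, is a consequence. Let $s\colon B^{\red}\to\Y(0)$ be the Kostant section.

\begin{cor}\label{cor:whit}
For every $G$, the functor $s^*\colon\IndL_{\mathcal N}(\Y(0))_w\to\QCoh(B^{\red})$ has a left adjoint $s_!$, and $\Phi(\cO_{\X(w)^{\sst}})\cong s_!\cO_{B^{\red}}$.
\end{cor}

\subsection{Earlier work}
Over smooth cameral curves the duality is due to Donagi--Pantev \cite{DP}; see also Chen--Zhu \cite{CZ1}. For $\mathrm{GL}_r$, Arinkin \cite{Ar} constructed the Cohen--Macaulay kernel and proved the equivalence for integral spectral curves. Melo--Rapagnetta--Viviani \cite{MRV} extended this to fine compactified Jacobians of reduced curves. For other groups and singular cameral curves there are the partial Fourier--Mukai transform of Arinkin--Fedorov \cite{AF} and the Poincar\'e line bundle of Li \cite{Li}.

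Beyond the elliptic locus, Toda proved Conjecture~\ref{conj} for $\mathrm{GL}_2$ with reduced spectral curves \cite{T1}. He then treated $\mathrm{GL}_r$, $\mathrm{SL}_r$ and $\mathrm{PGL}_r$ for spectral curves that are integral or have type $A$ singularities \cite{T2}. A version over the whole base, for $\mathrm{GL}_2$-Higgs bundles twisted by a line bundle of degree greater than $2g$, is announced in \cite{T3}.

\subsection{The key ingredients}
Arinkin's construction uses Hilbert schemes of a surface, and so is tied to spectral curves. The weight estimates of \cite{T1,T2} use resolutions of his sheaf that depend on the type of the singularities. We replace both.

\begin{enumerate}
\item By the geometric Langlands theorem \cite{GLC1,GLC5}, the Hecke eigensheaves of irreducible local systems form a flat family of holonomic $\cD$-modules. Modulo $p$ this family is a twisted Cohen--Macaulay sheaf, and we identify it with a twist of $\cP$. This proves Theorem~\ref{thm:intro}(1) for integral Hitchin fibers. The link between the two dualities in characteristic $p$ goes back to \cite{BB,CZ1}.
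\item The singularities of $\cP$ depend only on the Higgs field near the discriminant. We transplant them to an integral Hitchin fiber on a curve of large genus, in the spirit of Ng\^o's local constancy and product formula \cite{Ng}.
\item A direct summand of a maximal Cohen--Macaulay sheaf is supported on a union of irreducible components. The weights of $\cP$ can therefore be read off from regular Higgs bundles, where the computation is the one made for line bundles in \cite[Section 2]{T2}.
\item As in \cite{T1,T2}, we perturb the stability condition after an \'etale base change and use the vanishing of local cohomology along $\Theta$-strata. We prove the duality for the perturbed moduli spaces by the support argument of \cite{Ar,AF}. We pass to the full stacks by means of translations, which take the place of iterated Hecke operators.
\end{enumerate}

\subsection{Notation and conventions}
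We fix a maximal torus $T\subset G$, with Lie algebra $\mathfrak t$ and Weyl group $W$, and a square root $\Omega_C^{1/2}$. We choose a positive definite $W$-invariant form on $\fa=X_*(T)_{\mathbb Q}$. It identifies $\fa$ with $X^*(T)_{\mathbb Q}=X_*(\check T)_{\mathbb Q}$, and it identifies the Hitchin bases of $G$ and $\check G$. Elements of $\fa^W$ are called \emph{central}. We use the same letters $\chi,w$ for the images of $\chi,w$ in $\fa^W$. When $\nu\in\fa$ is used as a character or cocharacter, we replace it by a positive integral multiple; all conditions on $\nu$ are homogeneous. We put
\[
\eta(\nu)=(g-1)\sum_{\alpha(\nu)>0}\alpha(\nu)=\eta(-\nu),
\]
where $\alpha$ runs over the roots of $G$. Each construction for $G$ and $\Y$ has a counterpart for $\check G$ and $\X$, marked by a check where necessary.

Functors and fibers of complexes are derived. We abbreviate ``maximal Cohen--Macaulay'' to MCM. Theorem~\ref{thm:CM} and Proposition~\ref{prop:FM} can be checked after enlarging $k$, so in their proofs $k$ is uncountable.

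\section{Preliminaries}
This section collects what we need about Hitchin fibers and limit categories, and defines $\cP$.

\subsection{Moduli stacks of Higgs bundles}
Let $\mathfrak z=\Lie Z_G$. We have $\Hig_G=\Hig_G^{\mathrm{cl}}\times\mathfrak z[-1]$ and $\rB_G=B\times\mathfrak z[-1]$, where $B$ is an affine space. Put $d=\dim B$. The map $\Hig_G^{\mathrm{cl}}\to B$ is flat and lci, and $\dim\Hig_G^{\mathrm{cl}}=(2g-2)\dim G+\dim\mathfrak z$; see \cite[Section 2.2]{BD}.

For $b\in B$, let $\pi\colon\tC_b\to C$ be the cameral cover and $\tC_b^{\rs}$ its \'etale locus. Let $B^{\sm}\subset B^{\red}$ be the locus where $\tC_b$ is smooth. The values of $b$ at two general points of $C$ can be prescribed independently, so $B\setminus B^{\red}$ has codimension at least two.

The following facts are in \cite[Sections 2--4]{Ng} and \cite[Sections 2--3]{CZ1}. The results we quote from \cite{Ng} do not use the assumption, made in parts of that paper, that the twisting line bundle has degree greater than $2g-2$.

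\begin{enumerate}
\item[(a)] Let $J$ be the regular centralizer. The Picard stack $P$ of $J$-torsors on $C$ is smooth over $B^{\red}$ and acts on $\Y$. The Kostant section identifies $P$ with the open substack of regular Higgs bundles. This substack is dense in every fiber $\Y_b$, so the fibers are reduced. It is the whole fiber for $b\in B^{\sm}$.
\item[(b)] Objects of $P$ have automorphism group $Z_G$. Let $P_b^0$ be the identity component of the group of isomorphism classes in $P_b$. Its Lie algebra is $T_b^*B$, acting by Hamiltonian vector fields. For $b\in B^{\sm}$, the curve $\tC_b$ is connected, $P_b^0$ is an abelian variety, and $\pi_0(P_b)=\pi_1(G)$.
\item[(c)] For $y=(E,\theta)\in\Y_b$, the bundle $\pi^*E$ has a tautological $\theta$-stable Borel reduction wherever $\theta$ is regular. Let $E_T(y)$ be the induced $T$-torsor. If $2\rho^\vee$ is the sum of the positive coroots, then $E_T(s(b))=\pi^*(2\rho^\vee)(\Omega_C^{-1/2})$.
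\item[(d)] The maps $J\to\pi_*T\to J$ induce homomorphisms $\iota\colon P_b\to\Bun_T(\tC_b)$ and $\Nm\colon\Bun_T(\tC_b)\to P_b$, also in families. They satisfy
\[
E_T(\zeta y)=\iota\zeta\otimes E_T(y),\qquad \Nm\iota\zeta=\zeta^{|W|},\qquad \iota\Nm L=\bigotimes_{v\in W}v(L).
\]
\end{enumerate}

The map $\Nm$ is smooth and surjective over $B^{\red}$. Indeed, $\pi_*T\to J$ is generically a surjection of tori whose kernel is a torus, so it is surjective on $H^1$ of Lie algebras. Tori over $k(C)$ and $k((t))$ have trivial $H^1$. Hence every $J$-torsor is glued from elements of $J(k((t)))$ at finitely many points, and these elements are norms.

\subsection{Filtrations and degrees}
A \emph{chart} is a connected affine scheme $S$, \'etale over $B^{\red}$, with a section $\tc$ of $\tC_S^{\rs}\to S$. Charts cover $B^{\red}$. When working over a chart we keep the notation $\X,\Y$ for the base changes.

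Restricting $E_T$ to $\tc$ gives a map $\Y\to BT$. An automorphism of $y$ gives a $W$-equivariant map $\tC_b^{\rs}\to T$. Its image in $T/W$ extends to $C$ and is thus constant. So the map is locally constant, and is determined by its value at $\tc$. Therefore $\Aut(y)\subset T$, and $\Y\to BT$ is representable.

Let $\fa_b\subset\fa$ be the fixed space of the stabilizer in $W$ of the component of $\tC_b$ through $\tc$. For $\nu\in\fa_b$, let $Q_\nu$ be the parabolic subgroup whose roots satisfy $\alpha(\nu)\ge0$. Each $y\in\Y_b$ has a canonical generic reduction to the centralizer of $\nu$, and hence a $\theta$-stable reduction to $Q_\nu$ on all of $C$. These reductions are exactly the filtrations of $y$, that is, the maps $\Theta=\mathbb A^1/\mathbb G_m\to\Y$ sending $1$ to $y$.

Let $D_y(\nu)$ be the degree of the line bundle attached to this reduction and to the character $\nu$ of $Q_\nu$. A point $y\in\Y(\chi)_b$ is semistable if and only if
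\[
D_y(\nu)\le(\chi,\nu)\quad\text{for all }\nu\in\fa_b .
\]
If $\nu$ is a cocharacter of $\Aut(y)$, then $\nu\in\fa_b$ and $D_y(-\nu)=-D_y(\nu)$.

Each $\nu\in\fa_b$ also defines a character of $J$, hence a locally constant degree $\deg_\nu$ on $P_b$. For $\lambda\in X_*(T)$ put $\zeta_\lambda=\Nm\cO(\lambda\tc)\in P(S)$, and let
\[
t_\lambda\colon\Y(\chi)\xrightarrow{\sim}\Y(\chi+\lambda)
\]
be translation by $\zeta_\lambda$. The definitions and fact (c) give
\begin{equation}\label{eq:deg}
D_{\zeta y}(\nu)=D_y(\nu)+\deg_\nu\zeta,\qquad \deg_\nu\zeta_\lambda=(\lambda,\nu),\qquad D_{s(b)}(\nu)=-\check\eta(\nu).
\end{equation}

\begin{lemma}\label{lem:deg}
\begin{enumerate}
\item The function $y\mapsto D_y(\nu)$ is upper semicontinuous on $\Y_b$.
\item For every $y$ there is $\lambda$ such that $t_\lambda y\in\Y(0)^{\sst}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V$ be the irreducible representation with extremal weight $\nu$. Its $\nu$-weight line defines a line subbundle $L\subset V(E)$ of degree $D_y(\nu)$. Away from the discriminant, $L$ varies algebraically with $y$. Under specialization, the limit of $L$ is therefore a subsheaf of the new line subbundle. This proves (1).

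For (2), let $M$ be the centralizer of $\fa_b$, so that $\fa_b=X^*(M)_{\mathbb Q}$. Take the reduction $E_Q$ attached to a general element of $\fa_b$; the parabolic $Q$ has Levi factor $M$. Let $-\lambda$ lift the degree of $E_Q$ in $\pi_1(M)$. The reduction $E_Q$ filters $V(E)$, and one graded piece is the line bundle $L'$ attached to the character $\nu$. Generically $L$ lies in the corresponding step of the filtration and maps isomorphically to $L'$. So there is a nonzero map $L\to L'$, and $D_y(\nu)\le-(\lambda,\nu)$. Now apply \eqref{eq:deg}.
\end{proof}

\subsection{Perturbation of stability}\label{ss:GIT}
We stay over a chart. The stack $\Y(\chi)^{\sst}$ has a good moduli space projective over $S$ \cite{Fa,Si}. The $T$-torsor given by $\Y\to BT$ is an algebraic space which is cohomologically affine, hence affine, over the good moduli space. So $\Y(\chi)^{\sst}$ is the quotient by $T$ of a relatively affine scheme. The attracting locus of $\nu$ is the closed $\Theta$-stratum
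\[
\cS_\nu=\{y\in\Y(\chi)^{\sst}:\ \nu\in\fa_{h(y)},\ D_y(\nu)=(\chi,\nu)\}.
\]
Its center is the fixed locus of $\nu$. For a general $\epsilon\in\fa$ orthogonal to $\fa^W$, put
\[
Y^\epsilon=\Y(\chi)^{\sst}\setminus\bigcup_{(\epsilon,\nu)<0}\cS_\nu .
\]
Geometric invariant theory for the torus $T/Z_G$ gives the following.
\begin{enumerate}
\item[(i)] The open substack $Y^\epsilon$ misses $\cS_\nu$ for every non-central $\nu$ with $(\epsilon,\nu)\le0$.
\item[(ii)] It is a $Z_G$-gerbe over a Deligne--Mumford stack whose coarse space is projective over $S$.
\item[(iii)] Its complement in $\Y(\chi)^{\sst}$ has a $\Theta$-stratification whose cocharacters satisfy $(\epsilon,\nu)<0$.
\item[(iv)] The complement of $\bigcup_\epsilon Y^\epsilon$ in $\Y(\chi)^{\sst}$ is a finite union of fixed loci of non-central cocharacters.
\end{enumerate}
The Deligne--Mumford stack in (ii) is smooth and symplectic. It is flat over $S$, with trivial relative dualizing sheaf and connected reduced fibers of dimension $d$. Dimensions and Serre duality on $Y^\epsilon$ always refer to this stack. By \eqref{eq:deg}, the identity component of $P_b$ preserves $Y_b^\epsilon$.

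Together with the Harder--Narasimhan stratification, (iii) gives a $\Theta$-stratification of $\Y(\chi)\setminus Y^\epsilon$. A point $y$ in the center of a stratum with cocharacter $\nu$ satisfies
\begin{equation}\label{eq:strata}
D_y(\nu)>(\chi,\nu),\qquad\text{or}\qquad D_y(\nu)=(\chi,\nu)\ \text{ and }\ (\epsilon,\nu)<0 .
\end{equation}

\subsection{Limit categories}\label{ss:limit}
Let $\nu$ be a cocharacter of $\Aut(y)$. It acts trivially on $\Lie\Aut(y)$ and on the obstruction space. The nonzero weight spaces of the tangent complex at $y$ thus lie in degree zero. By Riemann--Roch, the positive weights add up to $2\eta(\nu)$ and the negative ones to $-2\eta(\nu)$.

The definition of limit categories in \cite{PT} and \cite[Section 2]{T2} therefore takes the following form. For a quasi-compact open $\U\subset\Y$, the category $\mathrm L(\U)_w$ consists of those $F\in\Coh(\U)_w$ such that, for all $y$ and $\nu$ as above,
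\begin{equation}\label{eq:window}
\text{the $\nu$-weights of }F|_y\text{ lie in }(w,\nu)+[-\eta(\nu),\eta(\nu)].
\end{equation}
One sets $\IndL(\Y)_w=\lim_{\U}\operatorname{Ind}\mathrm L(\U)_w$, and $\IndL_{\mathcal N}$ is the part with nilpotent singular support. Since $\Lie\Aut(y)$ has no nonzero nilpotent elements, $\IndCoh_{\mathcal N}=\QCoh$ on $\X$ and $\Y$.

Call $F\in\QCoh(\Y)_w$ \emph{admissible} if each $F|_\U$ lies in the cocomplete subcategory of $\QCoh(\U)$ generated by $\mathrm L(\U)_w$. Admissibility is preserved by \'etale base change and by the $t_\lambda$. We use two properties of $\IndL_{\mathcal N}(\Y)_w$. Its objects are admissible. It is a full cocomplete subcategory of $\QCoh(\Y)_w$ containing all perfect complexes that satisfy \eqref{eq:window}.

The next lemma is a form of the quantization theorem of \cite{Te,HL}; compare \cite[Section 4.3]{T2}.

\begin{lemma}\label{lem:van}
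Let $\cS$ be a $\Theta$-stratum of a quasi-compact open $\U\subset\Y$, with cocharacter $\nu$. Let $F$ be a coherent complex whose $\nu$-weights at all points of the center are less than $2\eta(\nu)$. Then $R\Gamma_{\cS}(\U,F)=0$. The same holds in the cocomplete subcategory generated by such complexes.
\end{lemma}
\begin{proof}
By the description of the tangent complex and \cite[Lemma 1.3.2]{HL}, the derived stratum $i\colon\cS\to\U$ is a quasi-smooth closed immersion. Its normal bundle $N$ has negative weights with sum $-2\eta(\nu)$. The local cohomology of $F$ is a colimit of iterated extensions of shifts of $i_*(i^*F\otimes\det N\otimes\operatorname{Sym}^jN)$, $j\ge0$. These complexes have negative weights along the center, so they have no cohomology on $\cS$ \cite[Section 1.5]{HL}. Finally, $R\Gamma_\cS$ commutes with colimits.
\end{proof}

Push-forward from a fiber $\Y_b$ does not change the set of weights at a point. So the lemma also applies to complexes on $\Y_b$.

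\subsection{The Poincar\'e sheaf}
Write $\langle-,-\rangle$ for the Deligne pairing of a $\check T$-torsor and a $T$-torsor on the cameral curve.

\begin{thm}[{\cite{DP}, \cite[Theorem 3.4.1 and Appendix A]{CZ1}}]\label{thm:DP}
Over $B^{\sm}$ there is a biextension $\cP$ of $\check P\times_BP$ by $\mathbb G_m$ which identifies each Picard stack with the dual of the other, together with a $W$-equivariant isomorphism of biextensions
\begin{equation}\label{eq:AJ}
\cP(\xi,\Nm L)\cong\langle\iota\xi,L\rangle .
\end{equation}
On $\X(w)\times_B\Y(\chi)$ it has central weights $(\chi,w)$, and over $B^{\sm}$ it is the kernel of an equivalence $\Coh(\X(w))_{-\chi}\simeq\Coh(\Y(\chi))_w$.
\end{thm}

Putting $L=\iota\zeta$ gives
\begin{equation}\label{eq:power}
\cP(\xi,\zeta)^{|W|}\cong\langle\iota\xi,\iota\zeta\rangle .
\end{equation}
The right-hand side is defined over $B^{\red}$. On a smooth stack, a root of a line bundle given on a dense open subset has at most one extension. So the existence of an extension can be checked on the smooth cover $\mathrm{id}\times\Nm$. There $\langle\iota\xi,L\rangle$ is one, because $\iota\xi$ is $W$-equivariant. Thus $\cP$, its biextension structure, \eqref{eq:AJ} and \eqref{eq:power} all extend over $B^{\red}$.

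\begin{lemma}\label{lem:class}
The stack $\X\times_B\Y$ is lci and regular in codimension two, and the complement of $\check P\times_BP$ has codimension at least two. If $Z$ is a Noetherian local scheme with a regular morphism to $\X\times_B\Y$, then $\operatorname{Cl}(Z)$ is torsion-free.
\end{lemma}
\begin{proof}
By (a), the non-regular locus of $\Y$ has codimension at least two, and the locus in $\X\times_B\Y$ where both factors are non-regular has codimension at least three. Elsewhere $\X\times_B\Y$ is smooth over $\X$ or over $\Y$. A singular point of $\Y$ has a non-central cocharacter, so it comes from $\Hig_M^{\mathrm{cl}}$ for a maximal proper Levi subgroup $M$. Such points have codimension at least $(2g-2)(\dim G-\dim M)-1\ge3$.

A torsion class on $Z$ defines a cyclic cover which is \'etale outside codimension three. The cover is \'etale by purity for complete intersections \cite[X, Th\'eor\`eme 3.4]{SGA}, so the class is zero.
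\end{proof}

We define the \emph{Poincar\'e sheaf} $\cP$ on $\X\times_B\Y$ as the reflexive extension of the line bundle above. We will use the following observation twice.

\begin{enumerate}
\item[$(*)$] Let $Z$ be a local scheme over $B^{\red}$ and $Z'\subset Z$ an open subset. If $L$ is defined on $\tC_Z$ and $L'$ on $\tC_Z^{\rs}\cup\tC_{Z'}$, then $\langle L,L'\rangle$ extends from $Z'$ to a line bundle on $Z$.
\end{enumerate}
Indeed, $L$ is represented by relative Cartier divisors contained in $\tC_Z^{\rs}$, and the pairing is the norm of $L'$ along them.

By $(*)$, \eqref{eq:power} and Lemma~\ref{lem:class}, the sheaf $\cP$ is invertible on $\check P\times_B\Y$ and on $\X\times_BP$. By reflexivity, the biextension structure gives isomorphisms in families
\begin{equation}\label{eq:transl}
\cP(\xi x,y)\cong\cP(\xi,y)\otimes\cP(x,y),\qquad\cP(x,\zeta y)\cong\cP(x,\zeta)\otimes\cP(x,y).
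\end{equation}
Over a chart put $\cW_\lambda=\cP(-,\zeta_\lambda)$. By \eqref{eq:AJ}, this is the pull-back of the character $\lambda$ under $\X\to B\check T$, up to a line bundle on $S$.

\section{The Cohen--Macaulay property of the Poincar\'e sheaf}
The aim of this section is the following theorem.

\begin{thm}\label{thm:CM}
The sheaf $\cP$ is flat over $\X$ and over $\Y$. Its fibers $\cP_x$ on $\Y_b$ and $\cP_y$ on $\X_b$ are MCM.
\end{thm}

The Hitchin maps are Gorenstein. So the same then holds for the dual $\cP^\vee$, and forming the dual commutes with base change.

\subsection{Results on $\cD$-modules}
Until Subsection~\ref{ss:local}, the group $G$ is adjoint. Let $\LS$ be the stack of de Rham $\check G$-local systems on $C$. We use $\Omega_C^{1/2}$ to identify half-twisted $\cD$-modules on $\Bun_G$ with ordinary ones.

\begin{thm}\label{thm:GLC}
\begin{enumerate}
\item \textup{(\cite{GLC1,GLC5})} There is an equivalence between $\cD\text{-mod}(\Bun_G)$ and $\IndCoh_{\mathcal N}(\LS)$. It takes the Hecke functor of a representation $V$ of $\check G$, at a moving point of $C$, to the tensor product with the associated universal local system $V_\sigma$.
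\item \textup{(\cite{FR}, \cite[Theorem 6.1.3]{GLC1})} Let $\sigma\colon\Spec k\to\LS$ be irreducible, and let $\mathcal F_\sigma$ correspond to $\sigma_*k$. After a shift independent of $\sigma$, it is a holonomic $\cD$-module. Its characteristic cycle is the cycle of the scheme-theoretic fiber $h^{-1}(0)$.
\end{enumerate}
\end{thm}

In characteristic $p$, a prime denotes the Frobenius twist.

\begin{thm}\label{thm:charp}
\begin{enumerate}
\item \textup{(\cite[Section 3]{BB})} For a smooth variety $U$ of dimension $n$, the sheaf $\cD_U$ of crystalline differential operators is an Azumaya algebra of rank $p^{2n}$ on $T^*U'$. Inverse and direct images along a map of smooth varieties are computed by coherent pull-back and push-forward along the cotangent correspondence, up to a Morita equivalence depending only on the map.
\item \textup{(\cite[Theorems 1.1 and 1.2]{CZ2})} Suppose $p\nmid|W|$. The $p$-curvature defines a map $\LS\to B'$. The stack $\check P'$ acts on $\LS$, by twisting with Frobenius pull-backs of torsors and their canonical connections. \'Etale locally on $B'$ there is a $\check P'$-equivariant isomorphism $\LS\cong\Hig'_{\check G}$.
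\end{enumerate}
\end{thm}

\subsection{The case of integral Hitchin fibers}
Let $B^{\mathrm{int}}\subset B^{\red}$ be the largest open subset over which $\X$ and $\Y(0)$ have geometrically irreducible fibers. By \cite[Propositions 4.10.3 and 6.3.3]{Ng}, a point with a reducible fiber comes from the Hitchin base of one of finitely many proper endoscopic groups $H$ of $G$ or $\check G$ over $C$. Such a base has dimension at most $(g-1)\dim H+\operatorname{rk}G$. Hence
\begin{equation}\label{eq:codim}
\operatorname{codim}(B^{\red}\setminus B^{\mathrm{int}})\ge2g-2-\operatorname{rk}G .
\end{equation}
For $b\in B^{\mathrm{int}}$ we have $\fa_b=0$, because each $\deg_\nu$ is locally constant. So over $B^{\mathrm{int}}$ all Higgs bundles are stable, and $\X$ and $\Y(0)$ are smooth and of finite type.

\begin{prop}\label{prop:int}
For adjoint $G$, Theorem~\ref{thm:CM} holds over $B^{\mathrm{int}}$.
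\end{prop}
\begin{proof}
By \eqref{eq:transl} we need only consider $\Y(0)$. As both factors are smooth, it suffices to prove that $\cP$ is MCM. The proof has four steps.

\step1{The de Rham kernel.}
Let $\Loc$ be the smooth variety of irreducible local systems framed at one point. The irreducible local systems form the stable locus of $\LS$, so the graph $\Loc\to\Loc\times\LS$ is finite. The push-forward of $\cO_\Loc$ is perfect, being coherent and supported in the smooth locus. By Theorem~\ref{thm:GLC}(1) it corresponds to a compact object $\cK$ of $\QCoh(\Loc)\otimes\cD\text{-mod}(\Bun_G)$ with fibers $\mathcal F_\sigma$. Compact $\cD$-modules are coherent \cite{DG}, so $\cK$ is a coherent complex.

Take a quasi-compact open substack of $\Bun_G(0)$ containing the underlying bundles of $\Y(0)|_{B^{\mathrm{int}}}$. Adding a sufficiently deep level structure at a point $c_0$ gives a smooth variety $U$, of dimension $n$ say. It is a torsor under a connected group $H$ over this substack. From now on $\cK$ denotes the pull-back to $\Loc\times U$, shifted as in Theorem~\ref{thm:GLC}(2). It is $H$-equivariant.

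The $\mathcal F_\sigma$ and their holonomic duals lie in degree zero. Apply Lemma~\ref{lem:flat} below to $\cK$ and to its dual. We find that $\cK$ is a module, flat over $\Loc$, and that
\begin{equation}\label{eq:ext}
\mathcal Ext^i_{\cO\otimes\cD_U}(\cK,\cO\otimes\cD_U)=0\qquad(i\ne n).
\end{equation}

Choose $\lambda$ in the coroot lattice whose values $\alpha_i(\lambda)$ on the simple roots are positive and pairwise distinct. Let $\Pi$ be the set of weights of the representation $V_\lambda$ of $\check G$. Every linear automorphism preserving $\Pi$ lies in $W$. Indeed, it permutes the vertices $W\lambda$ of the convex hull, and the edges at $\lambda$ contain different numbers $\alpha_i(\lambda)+1$ of points of $\Pi$.

Let $C^\circ\subset C\setminus\{c_0\}$ be open with an \'etale coordinate. An equivariant resolution of the Schubert variety $\overline{\mathrm{Gr}}_\lambda$, which is an isomorphism over the open orbit, gives a smooth Hecke correspondence
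\[
U\times C^\circ\xleftarrow{\ q\ }\mathrm{Hk}\xrightarrow{\ r\ }U_1 .
\]
Here $q$ is projective and $U_1\supset U$ is a larger variety of the same kind; we choose the level deep enough for both. By the decomposition theorem and Theorem~\ref{thm:GLC}(1),
\begin{equation}\label{eq:hecke}
\bigoplus_i\mathcal H^i(q_*r^*\cK)\cong\cK\otimes V_\sigma ,
\end{equation}
where $V$ is the sum of one copy of $V_\lambda$ and of representations $V_\mu$ with $\mu<\lambda$.

\step2{Reduction modulo $p$.}
Spread out all these data, together with $\cP$ and \eqref{eq:AJ} over $B^{\mathrm{int}}$, over a finitely generated subring of $k$. Specialize at a general closed point, and extend the residue field to an uncountable algebraically closed field of characteristic $p\gg0$. The locus where $\cP$ is not MCM is constructible, so it suffices to treat this specialization.

Generic freeness holds for coherent $\cO\otimes\cD_U$-modules, by means of good filtrations. We may therefore assume that the equivariance, \eqref{eq:ext} and \eqref{eq:hecke} persist, and that $\cK_\sigma$ has characteristic cycle $[h^{-1}(0)]$ for general $\sigma$. Moreover $\cK$ stays torsion-free over $\Loc$. Indeed, locally on $\Loc$ there is a function $f$ acting injectively on $\cK$ with $\cK[f^{-1}]$ free, and both properties persist.

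We may also assume that $\Loc$ contains all framed irreducible local systems in characteristic $p$. To see this, recall that every bundle has a Borel reduction whose simple root degrees are bounded below in terms of $g$. If one of them is large, the second fundamental form of the corresponding maximal parabolic reduction vanishes. So irreducible local systems are bounded independently of $p$. In a bounded family, the reducible locus in characteristic zero is the image of a finite type stack of flat reductions, and we remove the image of a model of that stack.

Local systems over $(B^{\mathrm{int}})'$ are irreducible, since $\fa_b=0$ there. We replace $\Loc$ by its open part over $(B^{\mathrm{int}})'$.

By Theorem~\ref{thm:charp}(1), $\cK$ is now a twisted coherent sheaf on $\Loc\times T^*U'$. We measure its multiplicities after splitting the Azumaya algebra. By \eqref{eq:ext} it is Cohen--Macaulay of codimension $n$. By equivariance it is supported over the zero locus of the moment map of $H$, which parametrizes Higgs bundles with level structure. Write $\Y'_U$ for the part of this locus over $(B^{\mathrm{int}})'$.

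\step3{The support of $\cK$ and the Hecke property.}
Let $\sigma$ be general, with image $b\in B'$. The functor $q_*r^*$ is computed by the correspondence
\[
\Gamma=\{(z,\theta,\tau,\theta_1):z\in\mathrm{Hk}',\ q^*(\theta,\tau)=r^*\theta_1\text{ at }z\},
\]
where $\tau$ is a covector at the point $c$ of modification. Suppose $z$ has relative position $\mu$. The defining equation then holds along the orbit of $t^\mu$. This says that $\theta=\theta_1$ away from $c$ and, by differentiating the transition function $(t-c)^\mu$ in $c$, that $\tau=\mu(\theta(c))$. In particular $\tau$ is the value of an element of $\Pi$ on the semisimple part of $\theta(c)$. Other sign conventions amount to applying $\theta\mapsto-\theta$ or the Chevalley involution of $\LS$, and we normalize $\cK$ by these involutions.

Suppose $\theta\in\operatorname{Supp}\cK_\sigma$. At a general point $c$, let $a,a_1\in\mathfrak t$ represent $b(c)$ and $h(\theta)(c)$. Regard them as additive maps on $\mathbb Z\Pi/p$; the map $a$ is injective because $b$ is general. The $p$-curvature of $V_\sigma$ has eigenvalues $a(\Pi)$, so \eqref{eq:hecke} gives $a(\Pi)\subset a_1(\Pi)$. Counting shows that the two sets are equal. Hence $a=a_1\circ\gamma$ for an automorphism $\gamma$ of $\mathbb Z\Pi/p$ preserving $\Pi$. For $p\gg0$ the permutation $\gamma$ of $\Pi$ is linear over $\mathbb Z$, so $\gamma\in W$. Therefore $h(\theta)=b$.

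The fiber $\Y'_{U,b}$ is integral of dimension $n$, so the $n$-cycle of $\cK_\sigma$ is $m[\Y'_{U,b}]$ for some $m\ge0$. The Rees module of a good filtration degenerates $\cK_\sigma$ to the Frobenius push-forward of its associated graded, while scaling its support to the nilpotent cone. Since $h$ is flat, this gives
\[
p^nm\,[h^{-1}(0)]=p^n[h^{-1}(0)],
\]
so $m=1$. As $\cK$ is Cohen--Macaulay and torsion-free over $\Loc$, it is a twisted MCM sheaf of rank one on the integral scheme $\Loc\times_{B'}\Y'_U$.

Let $\tC^\circ\subset(\tC'_b)^{\rs}$ be the dense open subset over $C^\circ$ on which the elements of $\Pi$ take distinct values. For $\tc\in\tC^\circ$, the modifications at $c$ that preserve $\theta$ are the $t^\mu$ in the centralizer of $\theta$. So the only point of $\Gamma$ over $(\theta,\lambda(\tc))$ is
\[
\mathsf m(\theta,\tc)=\Nm\cO(\lambda\tc)\cdot\theta .
\]
It is a nondegenerate zero of the vector field $\theta$ on $\mathrm{Gr}_\lambda$, because no root vanishes on $\tc$. Near this point $\Gamma$ is thus smooth of the expected dimension, and embeds as the hypersurface $\tau=\lambda(\tc)$. Hence \eqref{eq:hecke} restricts to
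\begin{equation}\label{eq:abel}
\mathsf m^*\cK_\sigma\cong\cK_\sigma\boxtimes\sigma_\lambda\quad\text{on }\Y'_{U,b}\times\tC^\circ ,
\end{equation}
through a Morita equivalence that depends only on $b$. Here $\sigma_\lambda$ is the twisted line bundle given by the eigenspace of the $p$-curvature of $V_\sigma$ with eigenvalue $\lambda(\tc)$. By the definition of the action of $\check P'_b$, we have $(\xi\sigma)_\lambda=\sigma_\lambda\otimes\lambda(\iota\xi)$.

\step4{Comparison with $\cP$.}
Let $S\to(B^{\mathrm{int}})'$ be an \'etale neighborhood of an arbitrary point, over which $\LS\cong\X'$ and the Kostant section lifts to $\sigma_0\colon S\to\Loc_S$. This section lies in the smooth locus of $\Loc_S\to S$, so it is cut out by a regular sequence. Hence $\cK_{\sigma_0}$ is a twisted MCM sheaf of rank one on the smooth scheme $\Y'_{U,S}$. It therefore splits the Azumaya algebra, and
\[
\mathcal R=\mathcal Hom_{\cD}(\cK_{\sigma_0},\cK)
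\]
(taken in degree zero) is an untwisted MCM sheaf of rank one. It is $H$-equivariant and the Frobenius kernel acts trivially. So it descends to $\Loc_S\times_S\Y(0)'_S$.

Take $b$ general, so that $\Y(0)'_b$ is an abelian variety. Consider the morphism
\[
\Loc_b\to\Pic(\Y(0)'_b),\qquad\sigma\mapsto\mathcal R_\sigma\otimes\cP_\sigma^{-1}.
\]
By \eqref{eq:AJ} and \eqref{eq:abel}, its values at general points have isomorphic pull-backs along $\mathsf m(\theta,-)\colon\tC^\circ\to\Y(0)'_b$. This curve generates the abelian variety, because $W\lambda$ spans $\fa$ and $\Nm$ is surjective. So the pull-back map on Picard groups has countable kernel. Since $\Loc_b$ is irreducible, the morphism is constant, and it is trivial at $\sigma_0$.

By the seesaw principle, $\mathcal R$ and $\cP$ differ over a dense open subset of $S$ by a line bundle from the smooth scheme $\Loc_S$. Both sheaves are reflexive of rank one. All vertical divisors are pulled back from $S$, as the fibers are integral. Hence $\mathcal R$ and $\cP$ differ by a line bundle everywhere, and $\cP$ is MCM.
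\end{proof}

The following lemma was used in Step 1.

\begin{lemma}\label{lem:flat}
Let $M$ be a bounded coherent complex of $\cO_\Loc\otimes\cD_U$-modules whose fibers at all closed points of $\Loc$ lie in degree zero. Then $M$ is a module, flat over $\Loc$.
\end{lemma}
\begin{proof}
We may assume that both varieties are affine. We show by Noetherian induction that $M\otimes\cO_Z$ lies in degree zero for each integral closed $Z\subset\Loc$. The same then holds for all coherent sheaves in place of $\cO_Z$. By generic freeness, the cohomology modules of $M\otimes\cO_Z$ become free after inverting some nonzero $f\in\cO(Z)$. Those in nonzero degrees are therefore killed by a power of $f$. By induction $M\otimes\cO_Z/f$ lies in degree zero, so $f$ acts surjectively on them. Hence they vanish.
\end{proof}

\subsection{Proof of Theorem \ref{thm:CM}}\label{ss:local}
Now $G$ is arbitrary. For a torus $\cP$ is a line bundle, so assume that $G$ is not a torus. Fix $(x,y)$ over $b\in B^{\red}$, and put $R=\widehat\cO_{B,b}$. We compare $\cP$ near $(x,y)$ with the Poincar\'e sheaf of the group $G_1=G/Z_G$ on another curve $C_1$. Objects attached to $(G_1,C_1)$ carry the subscript $1$.

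\step1{The auxiliary curve.}
Choose coordinates $t_i$ at the zeros of the discriminant of $b$, and put $A=\prod_iR[[t_i]]$. We call the components of $\Spec A$ the \emph{discs}. The universal point of $B$ gives $a\in(\mathfrak t_1/W)(A)$, with discriminant $\Delta\in A$. By Weierstrass preparation, $A/\Delta^3$ is a free $R$-module of some finite rank $e$.

Take a curve $C_1$ of genus $g_1$ with $2g_1-2>(e+1)\operatorname{rk}G$, and choose the same number of points with coordinates. By Riemann--Roch and Nakayama's lemma, $H^0(\Omega_{C_1}^j)\otimes R\to A/\Delta^3$ is surjective for $j\ge2$. The points of $B_1$ with the same jets as $b$ form an affine subspace of codimension $e\operatorname{rk}G_1$, contained in $B_1^{\red}$. By \eqref{eq:codim} it meets $B_1^{\mathrm{int}}$. So there is a map $\Spec R\to B_1^{\mathrm{int}}$ whose germ $a_1$ on the discs satisfies $a_1\equiv a\bmod\Delta^3$.

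\step2{Identification on the discs.}
Let $p_j$ be basic invariants of $W$ on $\mathfrak t_1$. The matrix $M=((\nabla p_i,\nabla p_j))(a)$ has determinant $\Delta$ up to a scalar, which we normalize to $1$. Consider the $W$-equivariant maps
\[
f=\mathrm{id}+\Delta\sum_ju_j\nabla p_j,\qquad u_j\in A .
\]
Such a map takes elements with invariants $a$ to elements with invariants $a+\Delta Mu+\Delta^2Q(u)$, where $Q$ is polynomial with no terms of degree less than two. Write $a_1-a=\Delta^3a_2$. The new invariants equal $a_1$ as soon as
\[
u+\operatorname{adj}(M)Q(u)=\Delta\operatorname{adj}(M)a_2 .
\]
Successive approximation gives a solution with entries in $\Delta A$.

The gradients extend to equivariant self-maps of $\mathfrak g_1$ and of $\check{\mathfrak g}_1$, which preserve every Borel subalgebra. Since $f\equiv\mathrm{id}\bmod\Delta$, it is bijective on points with values in any $\Delta$-adically complete $A$-algebra. Thus $f$ identifies the Higgs fields on the discs with invariants $a$ and $a_1$, for both Lie algebras. It also identifies the cameral covers, the regular loci and the tautological Borel reductions.

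\step3{A common formal cover.}
Transport the Higgs field of $y$ to the discs of $C_1$ by $f$. On the punctured discs it is conjugate to the Kostant section, since tori over $k((t))$ have trivial $H^1$. Gluing gives a point $y_1\in\Y_1$ which is regular outside the discs.

Consider deformations over Artin local $R$-algebras. Let $\mathfrak D$ be the deformation groupoid of the Higgs bundle on the discs, with adjoint structure group and invariants $a$. Restriction and $f$ give maps
\[
\operatorname{Def}(y)\to\mathfrak D\leftarrow\operatorname{Def}(y_1).
\]
Both are formally smooth. Indeed, the complement of the centers of the discs is affine, and on it regular Higgs bundles with given invariants form a gerbe banded by the smooth group $J$. Lifts therefore exist and are unique up to isomorphism there, and likewise on the punctured discs. They can be glued to any lift on the discs.

Choose a versal deformation $\Spf R_0\to\operatorname{Def}(y)$, and lift its image in $\mathfrak D$ to a map $u_0\colon\Spf R_0\to\operatorname{Def}(y_1)$. Let $\zeta$ be a versal deformation of the trivial $J_1$-torsor, over a power series ring $R[[z]]$. Put $R_Y=R_0[[z]]$ and
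\[
u=\zeta\cdot u_0\colon\Spf R_Y\to\operatorname{Def}(y_1).
\]
We claim that $u$ is formally smooth. Take a small extension with kernel $I$, and a lift $y'$ of a point in the image of $u$. After translating by a lift of $\zeta^{-1}$, we may assume that $y'$ lifts a point $u_0(\bar v)$. Choose a lift $v$ of $\bar v$ with the same image as $y'$ in $\mathfrak D$. Then $u_0(v)$ and $y'$ are isomorphic on the discs and on the complement. They differ by an element of $H^1(C_1,\Lie J_1)\otimes I$, which we absorb in the lift of $\zeta$. This proves the claim.

So $R_Y$ is formally smooth over both $\Y_R$ and $(\Y_1)_R$. After trivializing $\zeta$ on the discs, the two Higgs bundles correspond there under $f$. Construct $R_X$ from $x$ in the same way, and put $Z=\Spec(R_X\widehat\otimes_RR_Y)$. By Proposition~\ref{prop:int} and base change, $\cP_1|_Z$ is flat over $R_X$ and $R_Y$ with MCM fibers. In particular it is reflexive of rank one. It remains to show that $\cP|_Z\cong\cP_1|_Z$.

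\step4{Comparison of divisor classes.}
By Lemma~\ref{lem:class}, it suffices to compare the two classes in $\operatorname{Cl}(Z)_{\mathbb Q}=\Pic(Z')_{\mathbb Q}$. Here $Z'\subset Z$ is the locus where the Higgs bundles are regular; it is the same for the two curves. By \eqref{eq:power} and $(*)$,
\[
|W|\,[\cP]=\langle E_{\check T}(x),E_T(y)\rangle ,
\]
where $x,y$ now denote the families over $Z$.

Expand this pairing in rational bases of characters. Characters of $G$ and $\check G$ give line bundles on all of $\tC_Z$, so they contribute zero by $(*)$. What remains is a rational combination of pairings $\langle\check L,L\rangle$ attached to characters in the two root lattices, and the same combination computes $|W|[\cP_1]$. We may choose the bases so that each $L$ is a quotient of $\pi^*V(E)$ for a representation $V$ of $G_1$.

Trivialize $E$ on the discs. A general vector of $V$ gives a section of $L$ over the discs which is nonzero at the generic points of the closed fiber. By Weierstrass preparation, its divisor $D$ is contained in a subscheme finite over $Z$. The line bundle $L(-D)$ is trivialized over the discs, so it extends to $\tC_Z$. By $(*)$, the class of $\langle\check L,L\rangle$ is the norm of $\check L$ along $D|_{Z'}\to Z'$. This involves only the data on the discs, which agree for $C$ and $C_1$ by Steps 2 and 3. Hence $[\cP]=[\cP_1]$. \qed

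\section{Weight estimates and duality for perturbed stability}
From now on we work over a chart $S$, unless stated otherwise.

\subsection{The weight estimate}
Let $\nu$ be a cocharacter of $\Aut(y)$. It acts on the sheaf $\cP_y$ on $\X_b$, and gives a weight decomposition $\cP_y=\bigoplus_n\cP_{y,n}$.

\begin{prop}\label{prop:wt}
If $x$ lies in the support of $\cP_{y,n}$, then
\[
-D_x(-\nu)-\eta(\nu)\le n\le D_x(\nu)+\eta(\nu).
\]
In particular, if $x\in\X(w)^{\sst}$ then $|n-(w,\nu)|\le\eta(\nu)$, and $n-(w,\nu)=\pm\eta(\nu)$ implies $x\in\cS_{\pm\nu}$. The same holds with $G$ and $\check G$ exchanged.
\end{prop}
\begin{proof}
First let $x$ be regular, corresponding to $\xi\in\check P_b$. Write $\iota\xi=\cO(\sum_i\mu_i\tc_i)$ with $\tc_i\in\tC_b^{\rs}$. By \eqref{eq:power}, the line $\cP(\xi,y)^{|W|}$ is $\bigotimes_i\mu_i(E_T(y))|_{\tc_i}$, up to a line independent of $y$. The weight of $\nu$ on it is $|W|\deg_\nu\xi$. So $n=\deg_\nu\xi$, and \eqref{eq:deg} for $\check G$ gives
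\[
D_x(\nu)=n-\eta(\nu),\qquad D_x(-\nu)=-n-\eta(\nu).
\]
In general, $\cP_{y,n}$ is a direct summand of an MCM sheaf by Theorem~\ref{thm:CM}. Its support is a union of irreducible components of $\X_b$, so regular points are dense in it. The inequalities now follow from Lemma~\ref{lem:deg}(1).
\end{proof}

\subsection{Two lemmas on the group action}
Fix a general $\epsilon$, and write $X=X^\epsilon\subset\X(w)^{\sst}$ and $Y=Y^\epsilon\subset\Y(\chi)^{\sst}$. Let $\check P_b^{\mathrm{aff}}$ be the identity component of the group of $\xi\in\check P_b^0$ such that $\iota\xi$ is trivial on the normalization of $\tC_b$. It is affine, because $\iota$ has finite kernel on $\check P_b^0$. Put $\delta(b)=\dim\check P_b^{\mathrm{aff}}$. The first lemma is Ng\^o's $\delta$-regularity for integrable systems; see \cite{AF}.

\begin{lemma}\label{lem:delta}
The locus $\{\delta\ge n\}$ has codimension at least $n$ in $S$.
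\end{lemma}
\begin{proof}
The group $\check P_b^{\mathrm{aff}}$ has a fixed point on the projective coarse space of $X_b$. The corresponding Hamiltonian vector fields vanish there, so $dh$ has rank at most $d-\delta(b)$. By generic smoothness, the locus where $dh$ has rank at most $d-n$ has image of dimension at most $d-n$.
\end{proof}

\begin{lemma}\label{lem:KS}
For every $b$, the derivative $\kappa\colon\Lie\check P_b^0\to H^1(Y_b,\cO)$ of $\xi\mapsto\cP_\xi$ is injective.
\end{lemma}
\begin{proof}
A linear volume form on $B$ and the two symplectic forms give relative volume forms on $X$ and $Y$. They trivialize the source and the target of
\[
\textstyle\bigwedge^d\Lie\check P^0\xrightarrow{\ \wedge^d\kappa\ }R^dh_*\cO_Y .
\]
So this map is a regular function $f$ on $S$. Over $B^{\sm}$ it does not depend on the chart or on $\epsilon$, and it is nonzero by Theorem~\ref{thm:DP}. It therefore descends to $B^{\red}$, and extends to $B$ because the complement has codimension at least two.

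Scaling the Higgs fields identifies the cameral curves, so it preserves $\kappa$ by \eqref{eq:power}. It multiplies the two relative volume forms by the same character. Hence $f$ is $\mathbb G_m$-invariant, and so it is a nonzero constant.
\end{proof}

\subsection{The Fourier--Mukai equivalence}
For $\mathrm{GL}_r$ the following is the theorem of \cite{Ar,MRV}.

\begin{prop}\label{prop:FM}
The kernel $\cP$ defines an equivalence $\Coh(X)_{-\chi}\simeq\Coh(Y)_w$, whose inverse has kernel $\cP^\vee[d]$.
\end{prop}
\begin{proof}
The kernel $\cP^\vee[d]$ defines the left and right adjoint. We prove that the first functor is fully faithful. The argument uses only statements symmetric in $G$ and $\check G$, so the adjoint is fully faithful too.

On $X\times_SX$ put
\[
K=p_{12*}(p_{13}^*\cP\otimes p_{23}^*\cP^\vee),
\]
where the $p_{ij}$ are the projections from $X\times_SX\times_SY$. Let $\Sigma$ be the support of $K$, and $\cO_\Delta$ the kernel of the identity of $\Coh(X)_{-\chi}$. We must show that the unit $\cO_\Delta\to K[d]$ is an isomorphism. It is one over $B^{\sm}$ by Theorem~\ref{thm:DP}.

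\step1{The dimension of $\Sigma$.}
If $(x,x')\in\Sigma_b$, some cohomology group $H$ of $\cP_x\otimes\cP_{x'}^\vee$ on $Y_b$ is nonzero. It is finite-dimensional. The identity component of $P_b$ acts on $Y_b$, so on this component \eqref{eq:transl} gives an isomorphism of vector bundles
\[
H\otimes\cO\cong H\otimes\cP(x,-)\otimes\cP(x',-)^{-1}.
\]
Taking determinants, we see that $\cP(x,-)\otimes\cP(x',-)^{-1}$ is torsion there.

Now fix any $(x,x')\in X_b\times X_b$, and let $N(x,x')$ be the closed set of $\xi\in\check P_b^0$ with $(x,\xi x')\in\Sigma_b$. If $\xi$ is a quotient of two of its elements, then $\cP(\xi,-)$ is torsion on the identity component of $P_b$. Pull it back along $\tc_1\mapsto\Nm\cO(\lambda\tc_1-\lambda\tc_2)$, where $\tc_2$ is fixed and $\tc_1$ runs over its component in $\tC_b^{\rs}$. By \eqref{eq:power}, the line bundle $\lambda(\iota\xi)$ is torsion on $\tC_b^{\rs}$ for every $\lambda$. Only countably many line bundles on the normalization have this property. Hence $N(x,x')$ lies in countably many cosets of $\check P_b^{\mathrm{aff}}$, and has dimension at most $\delta(b)$.

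The map $(\xi,x,x')\mapsto(x,\xi x')$ is smooth and surjective of relative dimension $d$. The preimage of $\Sigma_b$ maps to $X_b\times X_b$ with fibers $N(x,x')$. Therefore
\begin{equation}\label{eq:dim}
\dim\Sigma_b\le d+\delta(b).
\end{equation}
If equality holds, then $N(x,x')$ contains a coset of $\check P_b^{\mathrm{aff}}$ for some pair of regular points. By Lemma~\ref{lem:delta}, $\dim\Sigma\le2d$.

\step2{$K[d]$ is a Cohen--Macaulay sheaf of dimension $2d$.}
By Theorem~\ref{thm:CM}, $p_{13}^*\cP\otimes p_{23}^*\cP^\vee$ is an MCM sheaf, and its dual is obtained by exchanging the two copies of $X$. So $K$ lies in degrees $\le d$, and by Serre duality $K^\vee$ lies in degrees $\le0$. Both are supported in codimension at least $d$ on the Gorenstein stack $X\times_SX$. Dualizing, $K$ lies in degrees $\ge d$ and $K^\vee$ in degrees $\ge0$. This proves the claim.

\step3{If $(x,x')\in\Sigma_b$ and both points are regular, then $\ell=\cP_x^{-1}\otimes\cP_{x'}$ is trivial on $Y_b$.}
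By Step 2 and base change, $H^d(Y_b,\ell^{-1})\ne0$, so $H^0(Y_b,\ell)\ne0$. Regard $\ell$ as a line bundle on $\Y(\chi)_b$. For a non-central $\nu$, the stack $X$ misses at least one of $\cS_\nu$ and $\cS_{-\nu}$. By Proposition~\ref{prop:wt}, the $\nu$-weights of $\cP_x$ and $\cP_{x'}$ thus lie in a common half-open interval of length $2\eta(\nu)$. Lemma~\ref{lem:van} gives
\[
H^0(\Y(\chi)_b,\ell)=H^0(Y_b,\ell)\ne0 .
\]
The degree zero part of $P_b$ acts transitively on the regular locus of $\Y(\chi)_b$, and it preserves the isomorphism class of $\ell$ by \eqref{eq:transl}. So the base locus of $\ell$ contains no regular point. A general section therefore defines an effective Cartier divisor on $Y_b$.

The points $x,x'$ extend to \'etale local sections, and over $B^{\sm}$ the resulting deformation of $\ell$ is numerically trivial. So the divisor has degree zero against an ample class, and is empty.

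\step4{Conclusion.}
Suppose that a component of $\Sigma$ does not dominate $S$, and let $b$ be a general point of its image. The component has dimension $2d$ by Step 2. By Lemma~\ref{lem:delta}, equality holds in \eqref{eq:dim} and $\delta(b)>0$. By Steps 1 and 3, $\cP_\xi$ is then trivial on $Y_b$ for all $\xi\in\check P_b^{\mathrm{aff}}$. This contradicts Lemma~\ref{lem:KS}.

So $\cO_\Delta$ and $K[d]$ are Cohen--Macaulay sheaves with the same support, and it suffices to check the unit in codimension one. We may thus work near $(x,x)$ with $x$ regular. There $K[d]$ has the one-dimensional fiber $H^d(Y_b,\cO)$ in degree zero. Being Cohen--Macaulay and generically a line bundle on the diagonal, it is a line bundle on the diagonal. If the unit vanished at $(x,x)$, then the unit of the adjunction would vanish on the skyscraper sheaf at $x$. This would force $\cP_x=0$, which is false.
\end{proof}

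\section{The Dolbeault geometric Langlands equivalence}
We now pass from $X$ and $Y$ to the full stacks. Define
\[
\Phi\colon\QCoh(\X(w)^{\sst})_{-\chi}\to\QCoh(\Y(\chi))_w,\qquad\Phi(A)=p_{2*}(p_1^*A\otimes\cP).
\]
This makes sense over any scheme \'etale over $B^{\red}$. It commutes with colimits and with base change.

\begin{lemma}\label{lem:image}
The functor $\Phi$ takes values in $\IndL_{\mathcal N}(\Y(\chi))_w$.
\end{lemma}
\begin{proof}
The source is generated by perfect complexes, as $\X(w)^{\sst}$ is a quotient of a quasi-projective scheme. Let $A$ be perfect. Then $\Phi(A)$ is perfect, because $\cP$ is flat over $\Y$ and the good moduli space of $\X(w)^{\sst}$ is projective over the base. The weight $n$ part of $\Phi(A)|_y$ is
\begin{equation}\label{eq:part}
R\Gamma(\X(w)_b^{\sst},A\otimes\cP_{y,n}).
\end{equation}
So \eqref{eq:window} holds by Proposition~\ref{prop:wt}.
\end{proof}

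\subsection{Restriction to the perturbed semistable locus}
Take $\chi=0$, and let $X,Y$ be as in the previous section. Using the projections from $\X(w)^{\sst}\times_SY$, define
\[
\Psi\colon\Coh(Y)_w\to\operatorname{Perf}(\X(w)^{\sst})_0,\qquad\Psi(F)=p_{1*}(\cP^\vee\otimes p_2^*F)[d].
\]
The values are perfect because $\cP^\vee$ is flat over $\X$. By Serre duality on $Y$,
\begin{equation}\label{eq:adj}
\Hom(\Psi F,A)\cong\Hom_Y(F,\Phi(A)|_Y)
\end{equation}
for all quasi-coherent $A$.

\begin{prop}\label{prop:key}
\begin{enumerate}
\item The functor $\Psi$ is fully faithful. Its image contains every perfect complex pulled back from the good moduli space.
\item For every admissible $F'$ on $\Y(0)$, restriction to $Y$ gives an isomorphism
\[
\Hom(\Phi\Psi F,F')\cong\Hom_Y(F,F'|_Y).
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\mathcal M\subset\operatorname{Perf}(\X(w)^{\sst})_0$ consist of the complexes whose $\nu$-weights, at every point fixed by $\nu$, lie in $[-\check\eta(\nu),\check\eta(\nu)]$ and are greater than $-\check\eta(\nu)$ when $(\epsilon,\nu)<0$. It contains the pull-backs from the good moduli space, whose weights are zero. By Lemma~\ref{lem:van} and (iii) of Subsection~\ref{ss:GIT}, the restriction $\mathcal M\to\Coh(X)_0$ is fully faithful.

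The stack $Y$ misses $\cS_\nu$ when $(\epsilon,\nu)<0$. So Proposition~\ref{prop:wt}, with the two groups exchanged, shows that $\Psi$ takes values in $\mathcal M$. The composite $\Coh(Y)_w\to\mathcal M\to\Coh(X)_0$ is an equivalence by Proposition~\ref{prop:FM}. Hence $\Psi$ is an equivalence onto $\mathcal M$. This proves (1), and by \eqref{eq:adj} it shows that the unit $F\to\Phi(\Psi F)|_Y$ is an isomorphism.

For (2), put $A=\Psi F$. Let $y$ lie in the center of a stratum of $\Y(0)\setminus Y$, with cocharacter $\nu$. We claim that the lowest allowed weight
\[
n=(w,\nu)-\eta(\nu)
\]
does not occur in $\Phi(A)|_y$. By Proposition~\ref{prop:wt}, the complex $A\otimes\cP_{y,n}$ is supported on $\cS_{-\nu}\subset\X(w)^{\sst}$. Let $x$ be a point of the center of this stratum over $b=h(y)$, and let $\nu$ now act through $\Aut(x)$. The weights of $A$ at $x$ are at least $-\check\eta(\nu)$, strictly so if $(\epsilon,\nu)<0$. By Proposition~\ref{prop:wt} with the groups exchanged, the weights of $\cP_y$ at $x$ are at least
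\[
-D_y(-\nu)-\check\eta(\nu)=D_y(\nu)-\check\eta(\nu).
\]
In both cases of \eqref{eq:strata}, the $\nu$-weights of $A\otimes\cP_{y,n}$ are therefore greater than $-2\check\eta(\nu)$. Lemma~\ref{lem:van}, applied to $\cS_{-\nu}$, shows that \eqref{eq:part} vanishes. This proves the claim.

By the claim and \eqref{eq:window}, the complex $\Phi(A)^\vee\otimes F'$ satisfies the hypothesis of Lemma~\ref{lem:van} on every stratum of $\Y(0)\setminus Y$. Its cohomology on any quasi-compact open union of strata containing $Y$ equals its cohomology on $Y$. Taking the limit proves (2).
\end{proof}

\subsection{Proof of the main theorem}

\begin{thm}\label{thm:main}
Over any open subset of $B^{\red}$, the functor $\Phi$ is an equivalence
\[
\QCoh(\X(w)^{\sst})_{-\chi}\xrightarrow{\ \sim\ }\IndL_{\mathcal N}(\Y(\chi))_w .
\]
\end{thm}
\begin{proof}
By Lemma~\ref{lem:image}, it suffices to show that $\Phi$ is fully faithful and that every admissible object lies in its image. By \'etale descent for $\QCoh$, we may do this over a chart.

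\step1{Full faithfulness.}
Let $\lambda\in X_*(T)$ have class $-\chi$, so that $t_\lambda\colon\Y(\chi)\to\Y(0)$. By \eqref{eq:transl},
\begin{equation}\label{eq:inter}
\Phi(A\otimes\cW_\lambda)\cong t_\lambda^*\Phi(A).
\end{equation}
By Proposition~\ref{prop:key}(2) and \eqref{eq:adj}, the map
\[
\Hom(A,A')\to\Hom(\Phi A,\Phi A')
\]
is an isomorphism for $A=\Psi F$ and all $A'$. By \eqref{eq:inter} it is also an isomorphism for $A=\Psi F\otimes\cW_\lambda$.

These objects generate $\QCoh(\X(w)^{\sst})_{-\chi}$ under colimits. Indeed, $\X(w)^{\sst}$ is the quotient by $\check T$ of a scheme affine over the good moduli space. So the category is generated by pull-backs of perfect complexes from that space, tensored with the $\cW_\lambda$, and Proposition~\ref{prop:key}(1) applies. Hence $\Phi$ is fully faithful.

\step2{Essential surjectivity.}
The functor $\Phi$ has a right adjoint. By considering the cone of the counit, it suffices to show that an admissible $F$ which is right orthogonal to the image of $\Phi$ is zero.

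Suppose that $F\ne0$. By Lemma~\ref{lem:deg}(2) and \eqref{eq:inter}, we may translate so that $\chi=0$ and $F$ is nonzero on $\Y(0)^{\sst}$. By Proposition~\ref{prop:key}(2), $F$ vanishes on $Y^\epsilon$ for every general $\epsilon$. By (iv) of Subsection~\ref{ss:GIT}, it is supported in $\Y(0)^{\sst}$ on a finite union of fixed loci of non-central cocharacters. We can therefore find an open substack $\U=[\Spec R/T]$ on which $F$ is nonzero and is supported on the fixed locus of a single non-central $\nu$.

This fixed locus lies in the attracting loci of both $\nu$ and $-\nu$ in $\U$. Given $\mu\in X^*(T)$, choose the sign of $\nu$ so that $(w+\mu,\nu)\le0$. The complex $F\otimes\mu$ lies in the cocomplete subcategory generated by coherent complexes with $\nu$-weights at most $\eta(\nu)$. We have $\eta(\nu)<2\eta(\nu)$, since $\nu$ is not central and $g\ge2$. So Lemma~\ref{lem:van} gives
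\[
R\Gamma(\U,F\otimes\mu)=R\Gamma_{\cS_\nu}(\U,F\otimes\mu)=0 .
\]
This holds for all $\mu$, so $F|_\U=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The derived Higgs stacks over $\rB_G^{\red}$ are $\X\times\mathfrak z[-1]$ and $\Y\times\mathfrak z[-1]$. The two categories in Conjecture~\ref{conj} are obtained from those in Theorem~\ref{thm:main} by tensoring with $\QCoh(\mathfrak z[-1])$. For the limit category this is \cite[Lemma 6.4]{T2}, whose proof applies unchanged to $\mathfrak z[-1]$ in place of $k[-1]$. So $\Phi\otimes\mathrm{id}$ is the required $\rB_G^{\red}$-linear equivalence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:whit}]
The sheaf $\cP$ is trivial along the Kostant section, so $s^*\circ\Phi\cong\check h_*$, where $\check h\colon\X(w)^{\sst}\to B^{\red}$. Since $\Phi$ is an equivalence, $\Phi\circ\check h^*$ is left adjoint to $s^*$.
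\end{proof}

\end{document}
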